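\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\Rb}{\overline{\mathbb R}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\title{Sets of real numbers with few cross ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For a set $A$ of $n$ reals, let $g(A)$ be its set of cross ratios and $h(A)$ its image under Jones's five-variable cross ratio function. We show that $|g(A)|=O(n^3)$ if and only if a M\"obius image of $A$ has bounded additive or multiplicative doubling, and that the same sets are the ones with $|h(A)|=O(n^4)$.

We then solve the extremal problem for $h$ for all large $n$. The minimum of $|h(A)|$ is $n^4/2-5n^3+O(n^2)$, and only projective images of the regular $n$-gon attain it.

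For $g$ we prove $|g(A)|\geq n^3/14$ for large $n$, within a factor of two of the value $n^3/8+O(n^2)$ for the regular $n$-gon. We prove the constant $1/8$ for all sets except projective images of sets with bounded additive doubling, where it remains open.
\end{abstract}

\section{Introduction}

We write $Y\ll Z$, $Z\gg Y$ or $Y=O(Z)$ when $|Y|\le CZ$ for a constant $C$. The letter $A$ denotes a subset of $\Rb=\R\cup\{\infty\}$ with $n$ elements, and $A^{(m)}$ is the set of ordered $m$-tuples of distinct elements of $A$.

\subsection{Growth of cross ratios}

Jones \cite{Jones} built expander functions from the \textbf{cross ratio}
\[X(a,b,c,d)=\frac{(a-b)(c-d)}{(b-c)(a-d)}.\]
His four- and five-variable examples have the images
\begin{align*}
g(A)&=\{X(q):q\in A^{(4)}\},\\
h(A)&=\{(X(a,b,c,d),X(a,b,c,e)):(a,b,c,d,e)\in A^{(5)}\}.
\end{align*}
He proved $|g(A)|\gg n^2$ and $|h(A)|\gg n^4/\log n$, and asked how far these bounds can be improved. The first is also implicit in work of Solymosi and Tardos \cite{SoT}. We do not treat his three-variable example.

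The strongest bounds that we know of in the literature are in a paper of Rudnev \cite{Rudnev}. Using an incidence estimate of Sharir and Solomon \cite{SS}, he obtained $|g(A)|\gg n^{2+2/11}$ and, along the way, $|h(A)|\gg n^4$. He suggested that the right order for $g$ is $n^3$, which is the order attained by arithmetic and geometric progressions. Here we identify all the sets that attain these orders, and then study the constants.

\subsection{Statement of results}

\begin{theorem}\label{t1}
For every $K$ there is $K'$ with the following property. If $|g(A)|\le Kn^3$ or $|h(A)|\le Kn^4$, then for some $\phi\in PGL_2(\C)$ the set $B=\phi(A)\setminus\{0,\infty\}$ satisfies
\[\min(|B-B|,|B/B|)\le K'n.\]
\end{theorem}

Conversely, this conclusion gives $|g(A)|\le(K'^3+8)n^3$ and $|h(A)|\le(K'^4+10)n^4$, since $X$ is invariant under $\phi$, translations and dilations.

Let $P_n=\{\tan(\pi j/n):0\le j<n\}$. This is a regular $n$-gon, since $x\mapsto(1+ix)/(1-ix)$ takes it to the group $\mu_n$ of $n$th roots of unity.

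\begin{theorem}\label{t2}
For all sufficiently large $n$ we have $|g(A)|\ge n^3/14$, whereas $|g(P_n)|=n^3/8+O(n^2)$. Moreover, there is an absolute constant $C$ such that
\[|g(A)|\ge n^3/8-Cn^2\]
unless $|B-B|\le Cn$ for some $B=\phi(A)\setminus\{\infty\}$ with $\phi\in PGL_2(\R)$.
\end{theorem}

\begin{theorem}\label{t3}
For all sufficiently large $n$,
\[|h(A)|\ge|h(P_n)|=\tfrac12n^4-5n^3+O(n^2),\]
with equality if and only if $A$ is an image of $P_n$ under $PGL_2(\R)$.
\end{theorem}

The proofs use compactness, and we give no values for $K'$, $C$ or the thresholds on $n$. Theorem \ref{t2} stops short of the analogue of Theorem \ref{t3}, and leaves the following question.

\begin{question}
Does $|g(A)|\ge(1/8-o(1))n^3$ also hold when $|A-A|=O(n)$?
\end{question}

Section \ref{s:back} fixes terminology. Section \ref{s:heights}, the main step, uses heights to show that many coincidences between cross ratios come from few transformations. Section \ref{s:coin} classifies coincidences inside multiplicative groups and progressions. Section \ref{s:inc} supplies incidence bounds, and Section \ref{s:proofs} deduces the three theorems.

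\section{Background on transformations and cross ratios}\label{s:back}

We always write $q=(a,b,c,d)$ and $q'=(a',b',c',d')$. A \textbf{match} is a pair $q,q'\in A^{(4)}$ with $X(q)=X(q')$. Equivalently, there is a transformation $\gamma\in PGL_2(\R)$, necessarily unique, with $\gamma q=q'$. Likewise the elements of $h(A)$ correspond to projective classes of five-tuples. Put $k(\gamma)=|\{a\in A:\gamma a\in A\}|$.

The value $X(q)$ determines the cross ratio of every rearrangement of $q$. It is unchanged by the Klein group $\mathcal V$ of double transpositions. Fixing one quadruple for each cross ratio and varying the fifth point gives
\begin{equation}\label{e:hg}
|h(A)|\ge(n-4)|g(A)|.
\end{equation}

A sequence of sets $A$ with $n\to\infty$ and $|g(A)|=O(n^3)$ will be called \textbf{thin}. We work along sequences, pass to subsequences freely, and allow implied constants to depend on the sequence. ``Almost all'' means a proportion $1-o(1)$, and $\E$ denotes a uniform average. By Cauchy--Schwarz, if $\gg n^4$ quadruples are divided into $O(n^3)$ cells, with $X$ constant on each, then $\gg n^5$ matches lie inside cells.

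\section{Heights, cells and matches}\label{s:heights}

\begin{proposition}\label{p:match}
A thin sequence of sets of real algebraic numbers has, along a subsequence, a family of $\gg n^5$ matches with one of these properties.
\begin{enumerate}
\item[(A)] For each $(a,a')$, the pairs $(b,b')$ and $(c,c')$ take $O(n^{11/10})$ values.
\item[(B)] The transformations have a common fixed point in $\C\cup\{\infty\}$.
\end{enumerate}
\end{proposition}

Note that (A) holds whenever $(a,a')$ determines the transformation.

The proof uses the product formula to control how long two points stay together in random partitions, and derives a variance estimate from this. That method, and the distinction between bounded and unbounded total height, come from OpenAI's work on pinned distances \cite{OAI}. No result of that paper is assumed. The additional difficulty here is that a small cross ratio does not reveal whether $a$ is close to $b$ or $c$ is close to $d$.

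\subsection{Depths}

Let $\hgt$ be one plus the absolute logarithmic Weil height.

\begin{lemma}\label{l:height}
In proving Proposition \ref{p:match} we may assume that
\[\max_q\hgt X(q)\ll\E_q\hgt X(q).\]
\end{lemma}

\begin{proof}
Let $H_0$ be least such that, for some $e\in A^{(3)}$, the set $A_1=\{x\in A:\hgt X(e,x)\le H_0\}$ has at least $n/3$ elements. Use $X(e,x)$ as a coordinate. A transformation taking three points of $A_1$ into $A_1$ has height $O(H_0)$. Two distinct such transformations agree only at the roots of a quadratic form of height $O(H_0)$. So for a suitable constant $C\geq 1$ they agree at no point of $A$ outside $A_2=\{x\in A:\hgt x\le CH_0\}$.

If $|A\setminus A_2|\ge n/3$, take the matches among quadruples with $a\notin A_2$ and $b,c,d\in A_1$. There are $\gg n^5$ of them and $(a,a')$ determines the transformation, so (A) holds.

Otherwise replace $A$ by $A_2$, whose cross ratios have height $O(H_0)$. By minimality, for each triple $e'$ at least $n/3$ points $x\in A_2$ have $\hgt X(e',x)\ge H_0$.
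\end{proof}

Return to a coordinate with $\infty\notin A$. Choose a number field $\K\subset\C$ containing $A$, the entries of $SL_2$ matrices for the transformations of all matches, and the eigenvalues of all quotients of two such matrices. Its absolute values $|\cdot|_v$ extend the usual ones on $\mathbb Q$. \emph{Every sum $\sum_v$ carries the weights $[\K_v:\mathbb Q_v]/[\K:\mathbb Q]$.} Let $\epsilon=1$ at archimedean places and $\epsilon=0$ elsewhere, so $\sum_v\epsilon=1$. We usually omit $v$ from the notation.

At each place take a smallest closed disc that is centred in $A$ and contains more than half of $A$. Write it as $|x-x_0|\le|r|$, with $x_0,x_0+r\in A$, and put
\[\|(x,y)\|=|r|^{-1/2}\,|(x-x_0y,ry)|.\]
The norm on the right is Euclidean if $\epsilon=1$ and the maximum norm otherwise. We have $\sup_p|\det(x,p)|/\|p\|=\|x\|$. For distinct $x,y\in\mathbb P^1(\K)$, represented by vectors, define
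\[\rho(x,y)=\frac{|\det(x,y)|}{\|x\|\|y\|},\qquad G_{xy}=\epsilon-\log\rho(x,y),\qquad u(x)=\frac12+\sum_v\log\|x\|.\]
If $\epsilon=0$ then $\rho\le1$ is an ultrametric. If $\epsilon=1$ it is the chordal distance on a sphere of diameter $1$. Thus the \textbf{depth} $G_{xy}$ is at least $\epsilon$, and
\begin{gather}
\sum_vG_{xy}=u(x)+u(y),\label{e:prod}\\
G_{xz}\ge\min(G_{xy},G_{yz})-\epsilon,\label{e:ultra}\\
\ell:=-\log|X(q)|=G_{ab}+G_{cd}-G_{bc}-G_{ad}.\label{e:ell}
\end{gather}
Here \eqref{e:prod} is the product formula.

A $\rho$-ball of radius less than $1$, or less than a small absolute constant if $\epsilon=1$, either misses the chosen disc or has diameter less than $|r|$. So it contains at most half of $A$. Consequently, at each place and for each $(a,b)\in A^{(2)}$,
\begin{equation}\label{e:half}
G_{bc}+G_{ad}\ll\epsilon\quad\text{for $\gg n^2$ pairs $(c,d)$.}
\end{equation}
Put $m=\E G_{ab}\ge\epsilon$ and $H=\sum_vm\ge1$. By \eqref{e:ell} and \eqref{e:half}, $G_{ab}\ll\epsilon+\E_{c,d}|\ell|$, so $\sum_vG_{ab}\ll\max\hgt X(q)$. Also $\E\hgt X(q)\ll H$ by \eqref{e:ell}. Lemma \ref{l:height} and \eqref{e:prod} now give
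\begin{equation}\label{e:bounded}
\sum_vG_{ab}\ll H,\qquad |u(a)|\ll H\qquad\text{for all distinct }a,b\in A.
\end{equation}

For $C\ge4$, let $e_C=e_C(q,v)$ be the second largest of the four depths in \eqref{e:ell} if the largest exceeds $Cm/2$, and $0$ otherwise. Write $\wedge$ for minimum.

\begin{lemma}[Truncation lemma]\label{l:trunc}
We have $\E_q\sum_ve_C\ll C^{-1/2}H$. For every $y\ge Cm$,
\begin{align}
\sgn(\ell)(|\ell|\wedge y)&=G_{ab}\wedge y+G_{cd}\wedge y-G_{bc}\wedge y-G_{ad}\wedge y+O(e_C),\label{e:low}\\
(\ell-y)_+&=(\max(G_{ab},G_{cd})-y)_++O(e_C).\label{e:high}
\end{align}
\end{lemma}

\begin{proof}
We may assume $m>0$. Fix $a$. By \eqref{e:ultra}, $a$ and the points $b$ with $G_{ab}>Cm/2$ have mutual depths at least $Cm/4$. By Markov's inequality there are $O(C^{-1/2}n)$ such $b$. Now $e_C$ is at most the sum of $G_{xy}1[G_{zw}>Cm/2]$ over distinct pairs $xy,zw$ from $q$. Averaging first over a point of $zw$ outside $xy$ gives $\E e_C\ll C^{-1/2}m$.

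Both identities are exact if the four depths are at most $y/2$. Otherwise they become exact when the three smallest depths are replaced by $0$, which changes each side by $O(e_C)$.
\end{proof}

\subsection{Large depths}

Put $R=n^{1/20}$ and $\tau=Rm$. Give the space of pairs $(v,t)$ the measure $\sum_vdt$, denoted by $|\cdot|$. For $\lambda=X(q)$ define
\[T_{ab}=\{(v,t):\tau<t\le G_{ab}\},\qquad N_\lambda=\{(v,t):\tau<t\le\ell\}.\]
These sets have measure $O(H)$. By Lemma \ref{l:trunc} with $C=R$, almost all $q$ satisfy
\begin{equation}\label{e:union}
|N_\lambda\triangle(T_{ab}\cup T_{cd})|=o(H),\qquad|T_{ab}\cap T_{bc}|=o(H).
\end{equation}
Also put $\beta_{ab}=\sum_v\epsilon\min(1,e^{G_{ab}-\tau})$. Markov's inequality gives $\E\beta_{ab}\le e^{-R/2}+2/R$.

\begin{lemma}[Cells lemma]\label{l:cells}
Fix $\delta>0$. For large $n$, all but $\delta n^4$ quadruples can be divided into $O_\delta(n^3)$ cells with the following property. If $q,q'$ share a cell, then $X(q)=X(q')$, and
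\[|T_{xy}\triangle T_{x'y'}|\le\delta H,\qquad\beta_{xy}\le\delta H\]
for each of the six pairs $xy$ of entries of $q$.
\end{lemma}

\begin{proof}
The condition on $\beta$ costs $o(n^4)$ quadruples. By symmetry and common refinement it suffices to treat the pair $ab$, with $O(\delta)$ in place of $\delta$. We use a fingerprint argument in the manner of Kleitman and Winston \cite{KW}.

For a finite sequence $s$ of points $(v,t)$, let $E_s$ be the set of $(x,y)\in A^{(2)}$ such that $T_{xy}$ contains all of $s$. If $E_s\ne\emptyset$, let $Z_s$ consist of the points lying in $T_{xy}$ for at least $R^{-1/2}|E_s|$ pairs from $E_s$. Then $|Z_s|\ll R^{1/2}H$. Any point lies in $T_{cd}$ for a proportion at most $1/R$ of all pairs, so
\begin{equation}\label{e:avoid}
\E_{c,d}|T_{cd}\cap Z_s|\ll R^{-1/2}H.
\end{equation}

If $|N_\lambda|\le\delta H$, the quadruples with cross ratio $\lambda$ that satisfy \eqref{e:union} can form a single cell. For every other $\lambda$, sample $L$ independent uniform points of $N_\lambda$, where $L$ is a large constant depending on $\delta$.

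Given $q$ with $X(q)=\lambda$, start with $s$ empty, read the sample in order, and append a point to $s$ whenever it lies in $T_{ab}\setminus Z_s$. Each addition divides $|E_s|$ by at least $n^{1/40}$ and keeps $(a,b)\in E_s$. So there are at most $80$ additions. As long as $|(T_{ab}\cap N_\lambda)\setminus Z_s|>\delta H$, the next point is appended with probability $\gg\delta$. Hence with probability at least $1-\delta$ we reach a subsequence $s$ of the sample, lying in $T_{ab}$, with
\[|(T_{ab}\cap N_\lambda)\setminus Z_s|\le\delta H.\]
Each sample point has density at most $1/(\delta H)$. So the probability that some subsequence $s$ lying in $T_{ab}$ has $|T_{cd}\cap Z_s|>\delta H$ is at most
\[2^L\sum_{j=0}^L(\delta H)^{-j-1}\int_{T_{ab}^j}|T_{cd}\cap Z_s|\,ds.\]
Its average over $c,d$ is $o(1)$ by \eqref{e:avoid}.

Together with \eqref{e:union}, this lets us fix the samples so that all but $O(\delta n^4)$ quadruples have a subsequence $s$ with $|T_{ab}\triangle(N_\lambda\cap Z_s)|\le3\delta H$. Label the cells by $(\lambda,s)$. There are at most $2^L|g(A)|$ labels.
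\end{proof}

\subsection{Small depths}

For $0\le t\le\tau$ define a partition of $A$, writing $a\sim b$ for points in the same part. If $\epsilon=0$, let distinct $a,b$ be equivalent when $G_{ab}\ge t$. If $\epsilon=1$, place the sphere in $\R^3$ and cut it by parallel slabs of width $\min(1,e^{1-t})$, with uniformly random direction and offset.

In the second case the projection of the chord $ab$ has length uniform on $[0,\rho(a,b)]$. So, with $x=\max(t,1)-G_{ab}$, the probability that $a\sim b$ is $1-e^x/2$ for $x\le0$ and $e^{-x}/2$ for $x\ge0$. Integrating gives, in both cases,
\begin{equation}\label{e:slab}
\int_0^y\Pr(a\sim b)\,dt=G_{ab}\wedge y-\tfrac12\epsilon e^{-|G_{ab}-y|}\qquad(\epsilon\le y\le\tau).
\end{equation}

Let $\Omega$ be the space of all choices of $v$, $t$ and slabs. It has measure $RH$. For $\omega\in\Omega$, take the indicator of the part containing $a$, scaled to be a unit vector in $\R^A$, and subtract the average of these vectors over $a\in A$. Call the result $\xi_a(\omega)$, so that $\xi_a\in L^2(\Omega;\R^A)$. If $p_a(\omega)$ is the proportion of $A$ in the part containing $a$, then
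\[\psi_{ab}(\omega):=\xi_a(\omega)\cdot\xi_b(\omega)=1[a\sim b]-p_a-p_b+\E_xp_x.\]
By \eqref{e:bounded} and \eqref{e:slab}, $\int p_a\ll H+RH/n\ll H$. Hence
\[\|\xi_a\|^2\ll RH,\qquad\|\psi_{ab}\|_2^2\ll\|\psi_{ab}\|_1\ll H\quad(a\ne b).\]
Put $\nu(a)=\int(p_a-\frac12\E_xp_x)$ and $z(a)=u(a)-\nu(a)$. For $a\ne b$, equations \eqref{e:prod} and \eqref{e:slab} give
\begin{gather}
\sum_vG_{ab}\wedge\tau=\nu(a)+\nu(b)+\langle\xi_a,\xi_b\rangle+O(1),\label{e:total}\\
|T_{ab}|\le z(a)+z(b)-\langle\xi_a,\xi_b\rangle\le|T_{ab}|+\beta_{ab}.\label{e:z}
\end{gather}
Finally put
\[\Delta(a,b)=\langle\xi_a,\xi_b\rangle+z(b)-z(a).\]
On $A^{(2)}$ this is $O(H)$. Its mean is $O(RH/n)=o(H)$, because $\sum_a\xi_a=0$.

\begin{lemma}[Variance lemma]\label{l:var}
Fix $a,a',b'$. Let $V$ be any set of points $b$ that occur with them in matches inside the cells of Lemma \ref{l:cells}. If $|V|\ge n^{1/10}$ and $n$ is large, then
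\[\|\E_{b\in V}\xi_b\|^2\le\E_{b\in V}\Delta(a,b)+5\delta H.\]
The same holds with $c,c'$ in place of $b,b'$.
\end{lemma}

\begin{proof}
For distinct $b,x\in V$ we have $|T_{ab}\triangle T_{ax}|\le2\delta H$. By \eqref{e:ultra},
\[|T_{bx}|\ge|T_{ab}\cap T_{ax}|-\beta_{ab}\ge|T_{ab}|-3\delta H.\]
Applying \eqref{e:z} to both ends gives
\[\langle\xi_b,\xi_x\rangle\le\langle\xi_a,\xi_b\rangle+z(x)-z(a)+4\delta H.\]
Average over $b\ne x$. Including the diagonal costs $O(RH/|V|)=o(H)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:match}}

\textbf{Case 1.} \emph{For some fixed $\eta>0$, there are $\gg n^2$ pairs with $\Delta\le-\eta H$.}

Then $\gg n^4$ quadruples have both $\Delta(a,b)\le-\eta H$ and $\Delta(a,c)\le-\eta H$. Apply the cells lemma with $\delta$ small, and take the matches between these quadruples inside cells. By the variance lemma, $(a,a',b')$ leaves fewer than $n^{1/10}$ choices of $b$, and similarly for $c$. So (A) holds.

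We may now assume that Case 1 holds along no subsequence. Since $\Delta=O(H)$ has mean $o(H)$, it follows that $\E|\Delta|=o(H)$. Adding $\Delta(a,b)$ and $\Delta(b,a)$ gives
\begin{equation}\label{e:orth}
\E|\langle\xi_a,\xi_b\rangle|=o(H).
\end{equation}
Put $\kappa(q)=\sum_v|\ell|\wedge\tau$. This depends only on the four-cycle $abcd$, and there are three four-cycles through the entries of $q$.

\textbf{Case 2.} \emph{For some fixed $\eta>0$, there are $\gg n^4$ quadruples with $\kappa\ge\eta H$ on all three cycles.}

Fix a large $C$. For $\lambda=X(q)$ put $y=\tau\wedge\max(Cm,|\ell|)$, and define $F_\lambda=\sgn(\ell)1[t\le y]$ on $\Omega$. Then $\|F_\lambda\|_2^2\ll CH$. By \eqref{e:low} and \eqref{e:slab},
\[\langle\psi_{ab}+\psi_{cd}-\psi_{bc}-\psi_{ad},F_\lambda\rangle=\kappa(q)+O\Big(\sum_ve_C+e^{-C/2}\Big).\]
If $C$ is large enough, then for $\gg n^4$ quadruples each cycle therefore has an edge $xy$ with $|\langle\psi_{xy},F\rangle|\ge\eta H/5$, where $F$ is the function belonging to that cycle. Two of these edges are distinct and adjacent, since otherwise they would lie in a perfect matching, which one cycle avoids.

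After relabelling and pigeonholing we have $\gg n^4$ quadruples with
\[\langle\psi_{ab},F\rangle\ge\eta H/5,\qquad\langle\psi_{ac},F'\rangle\ge\eta H/5.\]
Here $F,F'$ depend only on $X(q)$ and have squared norm $O(H)$. Consider any set of these quadruples with a common cross ratio. Testing against $F\otimes F'$ shows that, on this set,
\[\E_{q,q'}\langle\psi_{ab},\psi_{a'b'}\rangle\langle\psi_{ac},\psi_{a'c'}\rangle=\|\E_q\psi_{ab}\otimes\psi_{ac}\|^2\gg H^2.\]
Each inner product is $O(H)$. So for a constant $\eta'>0$, a proportion at least $\eta'$ of the pairs $q,q'$ from this set satisfy
\begin{equation}\label{e:corr}
|\langle\psi_{ab},\psi_{a'b'}\rangle|\ge\eta'H,\qquad|\langle\psi_{ac},\psi_{a'c'}\rangle|\ge\eta'H.
\end{equation}

Only now choose $\delta$, small in terms of the preceding constants. Discard the $o(n^4)$ quadruples with $\Delta(a,b)$ or $\Delta(a,c)$ above $\delta H$, and take the $\gg n^5$ matches inside cells that satisfy \eqref{e:corr}. Fix $a,a',b'$ and the sign of the first inner product, and let $V$ be the set of possible $b$. If $|V|\ge n^{1/10}$, the variance lemma gives
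\[\eta'H\le|\langle\E_V\psi_{ab},\psi_{a'b'}\rangle|\ll\|\E_V\xi_b\|H^{1/2}\ll\delta^{1/2}H,\]
a contradiction. The same applies to $c$, so (A) holds.

\textbf{Case 3.} \emph{Almost all quadruples have $\kappa=o(H)$ on some cycle.}

We first show that $H\to\infty$. Suppose $H=O(1)$, and let $\vartheta$ be the minimum of $|\ell|\wedge1$ over the three cycles. By averaging, some archimedean place has $m\le2H$ and $\E\vartheta=o(1)$. Take a weak limit $\mu$ of the uniform measures on $A$, viewed on the sphere at these places. It has no atoms, as $m$ is bounded. So $\mu^4$-almost every quadruple has a rearrangement with $|X|=1$.

Now $|X(a,b,c,d)|=1$ says that $b,d$ lie on one circle in which $a,c$ are mirror images. For fixed $a,c$ this has positive probability only if some such circle has positive measure. There are at most countably many circles of positive measure, and each determines $c$ from $a$. Hence $\mu^4(|X|=1)=0$, a contradiction. Thus $H\to\infty$, and terms $O(\epsilon)$ sum to $o(H)$.

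Next we show that the truncated depths $S_{xy}=G_{xy}\wedge\tau$ are negligible. Put
\[\Sigma_1=S_{ab}+S_{cd},\qquad\Sigma_2=S_{bc}+S_{ad},\qquad\Sigma_3=S_{ac}+S_{bd}.\]
For almost all $q$, after relabelling, \eqref{e:low} gives $\sum_v|\Sigma_1-\Sigma_2|=o(H)$. Also $\Sigma_3\ge\min(\Sigma_1,\Sigma_2)-2\epsilon$. Indeed if $S_{ab}$, say, is the largest of the four terms in $\Sigma_1,\Sigma_2$, then \eqref{e:ultra} gives $S_{ac}\ge S_{bc}-\epsilon$ and $S_{bd}\ge S_{ad}-\epsilon$. By \eqref{e:total} and \eqref{e:orth}, the three totals $\sum_v\Sigma_i$ agree up to $o(H)$ for almost all $q$. Together these facts give $\E\sum_v|\Sigma_i-\Sigma_j|=o(H)$ for all $i,j$. By \eqref{e:half}, $S_{ab}\ll\epsilon+\E_{c,d}|\Sigma_1-\Sigma_2|$, and therefore $\E\sum_vS_{ab}=o(H)$.

The function $u$ is $O(H)$ on $A$ and has mean $H/2$. Using also \eqref{e:union}, we find $\gg n^4$ quadruples with
\[u(a)\ge H/4,\qquad\sum_vG_{ab}\wedge G_{ac}=o(H),\qquad\sum_vS_{xy}=o(H)\text{ for all six pairs}.\]
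Take the matches between them inside cells, for a small fixed $\delta$. They satisfy $\sum_v|G_{xy}-G_{x'y'}|\le2\delta H$.

Let $\gamma\in SL_2(\K)$ represent the transformation of such a match, and put $s_x=\log(\|\gamma x\|/\|x\|)$. Then $s_x+s_y=G_{x'y'}-G_{xy}$, so $\sum_v(|s_a|+|s_b|+|s_c|)\ll\delta H$. Expanding a vector in the basis $a,b$ or $a,c$ by Cramer's rule bounds the operator norm:
\[\log\|\gamma\|\le\max(s_a,s_b,s_c)+G_{ab}\wedge G_{ac}.\]
Thus $\sum_v\log\|\gamma\|\ll\delta H$. Also $\|\gamma^{-1}\|=\|\gamma\|$, as $\det\gamma=1$.

If $(a,a')$ always determines the transformation, then (A) holds. Otherwise some non-scalar $\theta=\gamma_1^{-1}\gamma_2$ has $\theta a=\alpha a$, where $u(a)\ge H/4$. The matrix $\theta-\alpha^{-1}I$ has rank one and image spanned by $a$. So it is $p\mapsto\det(w,p)a$ for some nonzero $w\in\K^2$. Its norm is $\|a\|\|w\|\le2^\epsilon\|\theta\|$, and hence
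\[u(a)+u(w)\le2+O(\delta H).\]
For small $\delta$ it follows that $u(w)<0$, and that $u(\gamma w)\le u(w)+O(\delta H)<0$ for every $\gamma$ in our family. By \eqref{e:prod}, two distinct points cannot both have negative $u$. So every $\gamma$ fixes $w$, and (B) holds. \qed

\section{Coincidences in groups and progressions}\label{s:coin}

\subsection{Multiplicative groups}

A \textbf{relation} is an equation $\chi=\text{constant}$, where $\chi$ is a non-constant Laurent monomial of total degree zero with bounded exponents. Two relations are \textbf{independent} if their exponent vectors are not proportional.

\begin{lemma}[Groups lemma]\label{l:group}
Let $\Gamma\le\C^*$ have bounded rank. There are lists of $O(1)$ relations, in four and in five variables, with these properties.
\begin{enumerate}
\item If $q,q'\in\Gamma^{(4)}$ have $X(q)=X(q')$ and $q$ satisfies no listed relation, then $q'=t\sigma(q)^{\pm1}$ for some $t\in\Gamma$ and $\sigma\in\mathcal V$.
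\item If $p\in\Gamma^{(5)}$ is mapped into $\Gamma^{(5)}$ by a transformation not of the form $x\mapsto tx^{\pm1}$, then $p$ satisfies two independent listed relations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Evertse, Schlickewei and Schmidt \cite{ESS} proved that a homogeneous linear equation in $j$ variables from a group of rank $r$ has, up to scaling, $O_{j,r}(1)$ solutions with no vanishing proper subsum. Scale so that $a=a'=1$, clear denominators in $X(q)=X(q')$, and split the terms into minimal vanishing subsums. The ratios of terms within each subsum take $O(1)$ values. So the solutions lie on $O(1)$ cosets $W\subset(\C^*)^6$ of subtori from a fixed finite list, and the equation holds identically on each $W$. We keep only cosets that contain a solution with distinct entries.

If a nontrivial monomial in $b,c,d$ is constant on $W$, choose one depending only on the subtorus and list the resulting relation. Otherwise $b,c,d$ are multiplicatively independent on $W$.

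In that case let $[xy]$ be the divisor $x/y=1$ on $W$. If nonempty, it is a union of cosets of one subtorus of codimension one, which we call its direction, and it determines the function $x/y$ up to inversion. The six unprimed divisors have six different directions. Since $1+X=(a-c)(b-d)/((b-c)(a-d))$, the divisors of $X$ and $1+X$ are
\[[ab]+[cd]-[bc]-[ad]\quad\text{and}\quad[ac]+[bd]-[bc]-[ad].\]
These equal their primed versions. So the primed divisors have the same six directions, and $\{[a'b'],[c'd']\}=\{[ab],[cd]\}$, and likewise for the other two pairings.

After applying an element of $\mathcal V$ to $q$ and rescaling, we have $b'=b$. Then $c'\in\{c^{\pm1},(b/d)^{\pm1}\}$ and $c'/b\in\{(c/b)^{\pm1},d^{\pm1}\}$, which forces $c'=c$ or $c'=b/d$. The cross ratio determines $d'$. So $q'=q$ or $q'=b\,(b,1,d,c)^{-1}$.

(2) Suppose first that four of the five sub-quadruples of $p$ satisfy a relation from (1). Every relation involves at least two variables, so these four cannot all be proportional.

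Otherwise (1) applies to two sub-quadruples, say $(a,b,c,d)$ and $(a,b,c,e)$, and gives $\sigma,\sigma'\ne1$. The first three entries of $\sigma(a,b,c,d)$ and of $\sigma'(a,b,c,e)$ are then related by a map $tx^{\pm1}$. The first triple contains $d$ and the second contains $e$. If these occupy different positions, taking ratios with the remaining position gives a relation involving $d$ but not $e$, and one involving $e$ but not $d$. If they occupy the same position then, say, $(b,a,d)=t(b,a,e)^{\pm1}$. Since $d\ne e$ the sign is negative, and $a^2=b^2=de$. We add all such relations to the list.
\end{proof}

\subsection{Progressions}

A \textbf{progression} will mean a set $D=\{\sum_{i=1}^rm_i\omega_i:m_i\in\mathbb Z,\ |m_i|\le M_i\}$ of reals, with $r=O(1)$ and $\prod(2M_i+1)=O(n)$. Write $q\approx q'$ if $q'=t\sigma(q)+s$ for some $t,s\in\R$ and $\sigma\in\mathcal V$.

\begin{lemma}[Progressions lemma]\label{l:prog}
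Consider quadruples of distinct reals whose differences all lie in a progression $D$. After discarding $o(n^3)$ translation classes of them, $X(q)=X(q')$ implies $q\approx q'$.
\end{lemma}

\begin{proof}
We specialise and use divisor bounds, following an idea of Chang \cite{Chang}. The statement depends only on which integer polynomials of degree at most four, with coefficients $n^{O(1)}$, vanish at $(\omega_i)$. Take a cylindrical algebraic decomposition of $\R^r$ adapted to these polynomials \cite[Chapters 5 and 11]{BPR}. Its projection polynomials have bounded degree and coefficients $n^{O(1)}$. Each coordinate of a sample point can be taken to be $0$, a root of one of these over the preceding coordinates, the mean of two roots, or a root plus or minus $1$. Replace $(\omega_i)$ by the sample point of its cell and clear denominators. Then $D$ consists of integers of a number field of bounded degree, with all conjugates of size $n^{O(1)}$.

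Uniformly in fields of bounded degree, an ideal of norm $n^{O(1)}$ has $n^{o(1)}$ divisors. Also a fractional ideal has $(\log n)^{O(1)}$ generators of height $O(\log n)$, by the unit theorem and Northcott's theorem.

Call an ideal \emph{common} if it divides at least $n^{0.95}$ nonzero elements of $D$. There are at most $n^{0.05+o(1)}$ common ideals, and at most $n^{1.95+o(1)}$ pairs of nonzero elements of $D$ generate an ideal that is not common. Discard the $o(n^3)$ classes in which some two differences $x-y$, $x-z$ form such a pair.

Put $U_1=(a-b)(c-d)$ and $U_2=(b-c)(a-d)$. For the remaining quadruples, the ideal $(U_1,U_2)$ divides a product of four common ideals, so it takes at most $n^{0.2+o(1)}$ values. If $X(q)=X(q')$, then $U_i'=\theta U_i$ for $i=1,2$, where $\theta$ generates a quotient of two such ideals. So $\theta$ takes at most $n^{0.4+o(1)}$ values.

Use the coordinates
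\[x_1=a+b-c-d,\qquad x_2=a-b+c-d,\qquad x_3=a-b-c+d\]
on translation classes. As $x_2^2-x_3^2=4U_1$ and $x_1^2-x_2^2=4U_2$, the quantity $\alpha=x_i'^2-\theta x_i^2$ does not depend on $i$.

Fix $\theta=U'/U$ in one such representation, and fix $\alpha\ne0$. Then $U(x_i'+\sqrt\theta\,x_i)$ is an algebraic integer dividing $U^2\alpha$, and it determines $x_i$. So there are $n^{o(1)}$ possible $x_i$. Choosing $\theta,x_1,x_1'$ first shows that at most $n^{2.4+o(1)}$ classes occur with $\alpha\ne0$. Discard these too.

If $\alpha=0$ then $x_i'=\pm tx_i$ for a real $t$, whose sign we choose so that the number of minus signs is even. Since $\mathcal V$ acts by the even sign changes, $q\approx q'$.
\end{proof}

\section{Incidence theorems}\label{s:inc}

\subsection{Incidences for lines}

We use the Szemer\'edi--Trotter theorem \cite{ST} for Cartesian products. The complex case is due to Solymosi and Tardos \cite{SoT}.

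\begin{theorem}\label{t:ST}
If $B,B'\subset\C$ have $O(n)$ elements and $k\ge2$, then $O(n^4/k^3)$ lines contain at least $k$ points of $B\times B'$.
\end{theorem}

We also need a version with a good constant. Its proof counts nearby points on each line, as in \cite{SoT}, using a Gaussian change of variables like that in Barthe's proof of Young's inequality \cite{Barthe}.

\begin{lemma}\label{l:const}
Let $B,B'\subset\R$ have $n$ elements and let $m\in\{4,5\}$. Summing over the lines of positive slope that contain $k\ge2$ points of $B\times B'$, we have $\sum k^m\le(\Theta_m+o(1))n^{m+1}$, where
\[\Theta_m=\Big(\frac{\zeta(m-2)}{\zeta(m-1)}-1\Big)I_m,\qquad I_m=\Big(\frac{4m}{m+1}\Big)^{(m-1)/2}\frac{2\sqrt m}{m+1}.\]
In particular $\Theta_4<1.69$ and $\Theta_5<0.92$.
\end{lemma}

\begin{proof}
Put $j=m-1$ and $c=((m+1)/4m)^{1/2}$. With $\Phi$ the standard normal distribution function, let
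\[\Psi(x,y)=\Phi\big(c\Phi^{-1}(x)+c\Phi^{-1}(y)\big)\qquad(0<x,y<1).\]
Fix a small $\eta>0$. By Theorem \ref{t:ST}, lines with $k\le\eta n$ contribute $O(\eta n^{m+1})$. Replace each point of $B\times B'$ by its pair of ranks divided by $n$, and keep only the points in $[\eta^2,1-\eta^2]^2$. Each line with $k>\eta n$ becomes an increasing chain $Y_1,\dots,Y_{k'}$ with $k'\ge(1-5\eta)k$.

For fixed $s$, the $k'-s$ increments $\Psi(Y_{i+s})-\Psi(Y_i)$ are positive and sum to at most $s$. By convexity their $(-j)$th powers sum to at least $(k'-s)^m/s^j$. Each pair of points belongs to at most one line. So for fixed $L$,
\[\sum_{s\le L}s^{-j}\sum_{\text{lines}}(k'-L)^m\le n^{m+1}\Big(\iint\sum_{p,q\ge1}(p\Psi_x+q\Psi_y)^{-j}\,dx\,dy+o(1)\Big).\]
Here $(p,q)$ is the difference of ranks. The passage to the integral is by dominated convergence, since $\Psi_x,\Psi_y$ are continuous and bounded below on the smaller square.

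For $\alpha,\beta>0$, Cauchy--Schwarz on power series gives $(e^\alpha-1)(e^\beta-1)\ge(e^{\sqrt{\alpha\beta}}-1)^2$. Therefore
\[\sum_{p,q\ge1}(p\alpha+q\beta)^{-j}=\frac1{(j-1)!}\int_0^\infty\frac{t^{j-1}\,dt}{(e^{\alpha t}-1)(e^{\beta t}-1)}\le\frac{\zeta(j-1)-\zeta(j)}{(\alpha\beta)^{j/2}}.\]
Substituting $x=\Phi(s)$ and $y=\Phi(t)$, we find
\[\iint(\Psi_x\Psi_y)^{-j/2}=\frac{c^{-j}}{2\pi}\iint_{\R^2}e^{jc^2(s+t)^2/2-(m+1)(s^2+t^2)/4}\,ds\,dt=I_m.\]
Let $n\to\infty$, then $L\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Incidences for transformations}

Graphs of real projective transformations belong to a three-dimensional family of curves, and no two share a component. Sharir and Zahl \cite[Theorem 1.3]{SZ} prove the following for such a family.

\begin{theorem}[Sharir--Zahl]
For every $\varepsilon>0$, the number of incidences between $M$ points of $\R^2$ and $N$ such graphs is $O_\varepsilon(M^{6/11}N^{9/11+\varepsilon}+M^{2/3}N^{2/3}+M+N)$.
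\end{theorem}

Taking $M=n^2$, and noting that at most $n^6$ transformations have $k(\gamma)\ge3$, gives
\begin{equation}\label{e:SZ}
|\{\gamma:k(\gamma)\ge k\}|\ll\frac{n^{6.1}}{k^{11/2}}+\frac{n^4}{k^3}\qquad(k\ge n^{3/4}).
\end{equation}

\section{Proving Theorems \ref{t1}, \ref{t2} and \ref{t3}}\label{s:proofs}

\subsection{The structure of thin sequences}

\begin{proposition}\label{p:struct}
Every thin sequence has a subsequence of one of two kinds.
\begin{enumerate}
\item[(M)] For some $\phi\in PGL_2(\C)$, the set $B=\phi(A)\setminus\{0,\infty\}$ lies in a multiplicative group of bounded rank.
\item[(P)] For some $\phi\in PGL_2(\R)$, the set $B=\phi(A)\setminus\{\infty\}$ lies in a progression.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: there are $\gg n$ transformations with $k(\gamma)\gg n$.} This statement depends only on which pairs of quadruples match. After moving $A$ away from $\infty$, Tarski's transfer principle lets us assume for this step that $A$ is real algebraic. Take the matches of Proposition \ref{p:match}. A transformation accounts for at most $k(\gamma)^4$ of them.

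In case (B) the transformations are affine in a suitable complex coordinate. By Theorem \ref{t:ST}, those with $k(\gamma)\le\eta n$ account for $O(\eta n^5)$ matches.

In case (A), recall that $(a,a'),(b,b'),(c,c')$ determine $\gamma$. So $O(n^{2+2.2+0.75})=o(n^5)$ matches have $k(\gamma)<n^{3/4}$. By \eqref{e:SZ}, $O(\eta n^5)+o(n^5)$ matches have $n^{3/4}\le k(\gamma)\le\eta n$.

In both cases a small fixed $\eta$ leaves $\gg n^5$ matches with $k(\gamma)>\eta n$, which proves the claim.

\textbf{Step 2: a positive proportion of $A$ is structured.} Results of this kind go back to Elekes and Kir\'aly \cite{EK}. Let $\Sigma$ be the set of transformations from Step 1. By \eqref{e:SZ}, only $O(n)$ transformations have $k\gg n$. By Cauchy--Schwarz, $k(\gamma_1\gamma_2^{-1})\gg n$ for $\gg n^2$ pairs from $\Sigma$. Hence $\gamma_1\gamma_2^{-1}=\gamma_3\gamma_4^{-1}$ has $\gg|\Sigma|^3$ solutions in $\Sigma$.

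A finite subset of $GL_3(\C)$ with this property has a positive proportion of its elements in one coset of a nilpotent group. This is Tao's noncommutative Balog--Szemer\'edi--Gowers theorem \cite{Tao}, combined with the theorem of Breuillard, Green and Tao \cite{BGT} on approximate linear groups. We apply it through the adjoint embedding of $PGL_2(\C)$.

A nontrivial central element of the nilpotent group is conjugate to $x+1$ or to $tx$. Its centraliser is the translation group, or contains the dilation group with index at most two. So, in a suitable coordinate and for some $\gamma_0\in\Sigma$, there are $\gg n$ translations, or $\gg n$ dilations, each taking $\gg n$ points of $A$ into $\gamma_0^{-1}A$. For translations the coordinate can be taken real, since a real parabolic transformation has a real fixed point.

By Cauchy--Schwarz, $A$ has additive or multiplicative energy $\gg n^3$ in this coordinate. The Balog--Szemer\'edi--Gowers theorem \cite{TV} and Freiman's theorem in abelian groups \cite{GR} give $A_0\subset A$ with $|A_0|\gg n$ that lies in a group $\Gamma_0\le\C^*$ of bounded rank or, after translation, in a progression $D$. For $z\in A$, let $Q_z$ be the set of quadruples of distinct points $(z,b,c,d)$ with $b,c,d\in A_0$.

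\textbf{Step 3: the multiplicative case.} Suppose that $A\setminus\{0,\infty\}$ generates a group of unbounded rank. For any fixed $M$, choose $z_1,\dots,z_M$ in this set that are multiplicatively independent modulo $\Gamma_0$. Apply the groups lemma to $\langle\Gamma_0,z_1,\dots,z_M\rangle$. The relations exclude $O_M(n^2)$ quadruples from $\bigcup Q_{z_i}$.

For two of the others, reducing $q'=t\sigma(q)^{\pm1}$ modulo $\Gamma_0$ gives $\sigma=1$ and $t\in\Gamma_0$, and then independence gives $q'=q$. So $|g(A)|\ge M|A_0|^3-O_M(n^2)$. This is impossible for large $M$, so (M) holds.

\textbf{Step 4: the additive case.} Remove $\infty$ from $A$, and write $jD$ for the $j$-fold sumset. For $t\ne0$ let $r(t)=|\{x\in4D:tx\in4D\}|$. Every point of $D^2$ lies on a line of slope $t$ containing at least $r(t)$ points of $(5D)^2$. Since $|D|\gg n$, Theorem \ref{t:ST} gives
\begin{equation}\label{e:slopes}
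|\{t:r(t)\ge k\}|\ll n^2/k^2\qquad(k\ge2).
\end{equation}

Let $J(z,z')$ count the pairs $q\approx q'$ in $Q_z\times Q_{z'}$. Any slope $t$ that occurs has $r(t)\ge2$, since two points of $A_0$ are mapped into $A_0$. For fixed $t$ and $\sigma$, the quadruple $q$ determines $q'$. Subtracting two solutions shows that each of $b,c,d$ can change only by an element $x\in2D$ with $tx\in4D$. So slope $t$ contributes at most $4r(t)^3$. By \eqref{e:slopes}, $J(z,z')\ll n^3$, and the slopes with $r(t)\le\eta n$ contribute $O(\eta n^3)$.

Fix a large $M$, and suppose $z_1,\dots,z_M\in A$ have $J(z_i,z_j)\le n^3/M$ for $i\ne j$. Apply the progressions lemma to a progression containing all the sets $2D\pm z_i$ and $2D$. It leaves $\gg Mn^3$ quadruples in $\bigcup Q_{z_i}$, with $O(Mn^3)$ matches between them. So $|g(A)|\gg Mn^3$ with a constant independent of $M$, which is impossible.

A maximal family of such points $z_i$ therefore has fewer than $M$ members. Every other $z\in A$ has $J(z_i,z)>n^3/M$ for some $i$. Hence
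\[z\in D+t\cdot(2D+\{0,\pm z_i\})\]
for some $t$ with $r(t)\gg n$. By \eqref{e:slopes} there are $O(1)$ such $t$. For each of them, $Y=4D\cap t\cdot4D$ has $|t\cdot2D+Y|\le|6D|\ll|Y|$. Ruzsa's covering lemma \cite{TV} then covers $t\cdot2D$ by $O(1)$ translates of $Y-Y\subset8D$. Thus $A$ is covered by $O(1)$ translates of $9D$, and (P) holds.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

By \eqref{e:hg}, a failure of the theorem would give a thin sequence for which the best $K'$ tends to infinity. Apply Proposition \ref{p:struct}. In case (P) we have $|B-B|=O(n)$, a contradiction.

In case (M), choose for each $x\in B/B$ one pair $(a,b)$ with $a/b=x$, and extend it to quadruples and five-tuples from $B$ in all possible ways. No two of these tuples are dilates of each other. Relations involving only $a,b$ exclude $O(1)$ values of $x$. For each other $x$, almost all extensions satisfy no listed relation. By the groups lemma, a value of $g$ comes from at most eight of these quadruples, and a value of $h$ from at most two of these five-tuples. Therefore
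\begin{equation}\label{e:mult}
|g(A)|\ge(\tfrac18-o(1))|B/B|n^2,\qquad|h(A)|\ge(\tfrac12-o(1))|B/B|n^3.
\end{equation}
So $|B/B|=O(n)$, again a contradiction. \qed

\subsection{Proof of Theorem \ref{t2}}

A sequence of counterexamples to either lower bound, with $n\to\infty$ or $C\to\infty$ respectively, would be thin. So it suffices to examine the two cases of Proposition \ref{p:struct}.

In case (M), all but $O(n^3)$ quadruples from $B$ satisfy no listed relation. Each of these matches at most $8n$ quadruples, since $t$ is determined by $a'$, $\sigma$ and the sign. So $|g(A)|\ge n^3/8-O(n^2)$.

In case (P) we have $|B-B|=O(n)$. Apply Lemma \ref{l:const} with $B'=B$ and with $B'=-B$. By Cauchy--Schwarz, any set containing almost all of $B^{(m)}$ meets at least
\begin{equation}\label{e:classes}
(1-o(1))\frac{n^{m-1}}{2\Theta_m}
\end{equation}
affine equivalence classes. The progressions lemma discards $o(n^4)$ quadruples, and among the rest each cross ratio comes from at most four classes. Hence $|g(A)|\ge(1-o(1))n^3/(8\Theta_4)>n^3/14$.

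Finally, $P_n$ is in case (M). There are fewer than $n^3$ rotation classes in $\mu_n^{(4)}$. The group of order eight generated by $\mathcal V$ and inversion acts on them and preserves $X$, and each non-identity element fixes $O(n^2)$ classes. So $|g(P_n)|=n^3/8+O(n^2)$. \qed

\subsection{Proof of Theorem \ref{t3}}

The dihedral group of order $2n$ acts freely on $\mu_n^{(5)}$. Only $O(n^3)$ five-tuples satisfy two independent listed relations. By the groups lemma, the others are projectively equivalent only to their dihedral images. Thus
\begin{equation}\label{e:poly}
|h(P_n)|=\tfrac12(n-1)(n-2)(n-3)(n-4)+O(n^2).
\end{equation}
This is the stated formula, and it shows that $|h(P_n)|$ is strictly increasing for large $n$.

Now take any sequence with $n\to\infty$ and $|h(A)|\le|h(P_n)|$. It is thin by \eqref{e:hg}. It suffices to show that along a subsequence $A$ is an image of $P_n$.

Suppose (P) holds. Discard the $o(n^5)$ five-tuples that contain a quadruple discarded by the progressions lemma. Suppose that a remaining tuple $(a,b,c,d,e)$ is mapped to another by a non-affine transformation. Then for some $\sigma,\sigma'\ne1$ in $\mathcal V$, the first three entries of $\sigma(a,b,c,d)$ and of $\sigma'(a,b,c,e)$ are affinely equivalent. This leaves at most nine values of $e$ for given $a,b,c,d$, so we can discard these tuples too. Now \eqref{e:classes} gives
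\[|h(A)|\ge(1-o(1))\frac{n^4}{2\Theta_5}>0.54\,n^4,\]
contrary to \eqref{e:poly}.

So (M) holds, and \eqref{e:mult} gives $|B/B|\le(1+o(1))n<\frac32|B|$. Any two sets $a^{-1}B$, $b^{-1}B$ with $a,b\in B$ therefore share more than $|B|/2$ elements. So $|B\cap xB|>|B|/2$ for all $x\in B/B$, and $xB$ meets $yB$ for all $x,y\in B/B$. This argument, due to Freiman, shows that $B/B$ is a group. It must be $\mu_N$, with $N=(1+o(1))n$.

Thus $B$ lies in a coset $z\mu_N$. It follows that $\phi(\Rb)$ is the circle $|x|=|z|$, so $B=\phi(A)$ and $N\ge n$. Since $5(N-n)<N$, every five-tuple from $z\mu_N$ has a rotation lying in $B$. Hence $h(A)=h(P_N)$, and monotonicity forces $N=n$. So $A$ is an image of $P_n$ under a transformation, which is real because it takes three real points to real points. \qed

\begin{thebibliography}{99}
\bibitem{Barthe} F. Barthe. Optimal Young's inequality and its converse: a simple proof. \emph{Geom. Funct. Anal.} 8 (1998).
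\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Second edition, Springer, 2006.
\bibitem{BGT} E. Breuillard, B. Green and T. Tao. Approximate subgroups of linear groups. \emph{Geom. Funct. Anal.} 21 (2011).
\bibitem{Chang} M.-C. Chang. Factorization in generalized arithmetic progressions and applications to the Erd\H{o}s--Szemer\'edi sum-product problems. \emph{Geom. Funct. Anal.} 13 (2003).
\bibitem{EK} G. Elekes and Z. Kir\'aly. On the combinatorics of projective mappings. \emph{J. Algebraic Combin.} 14 (2001).
\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt. Linear equations in variables which lie in a multiplicative group. \emph{Ann. of Math.} 155 (2002).
\bibitem{GR} B. Green and I. Z. Ruzsa. Freiman's theorem in an arbitrary abelian group. \emph{J. London Math. Soc.} 75 (2007).
\bibitem{Jones} T. G. F. Jones. New results for the growth of sets of real numbers. arXiv:1202.4972.
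\bibitem{KW} D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41 (1982).
\bibitem{OAI} OpenAI. The weak pinned planar distance theorem. Preprint, September 2026, github.com/openai/math.
\bibitem{Rudnev} M. Rudnev. On distinct cross-ratios and related growth problems. arXiv:1705.01830.
\bibitem{SS} M. Sharir and N. Solomon. Incidences between points on a variety and planes in $\R^3$. arXiv:1603.04823.
\bibitem{SZ} M. Sharir and J. Zahl. Cutting algebraic curves into pseudo-segments and applications. \emph{J. Combin. Theory Ser. A} 150 (2017).
\bibitem{SoT} J. Solymosi and G. Tardos. On the number of $k$-rich transformations. \emph{Proc. 23rd Symposium on Computational Geometry}, 2007.
\bibitem{ST} E. Szemer\'edi and W. T. Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3 (1983).
\bibitem{Tao} T. Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28 (2008).
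\bibitem{TV} T. Tao and V. Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
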